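\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lm}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{remark}[Thm]{Remark}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\asdim{\operatorname{asdim}}
\def\AN{\operatorname{asdim}_{\rm AN}}
\def\cd{\operatorname{cd}}
\def\vcd{\operatorname{vcd}}
\def\diam{\operatorname{diam}}
\def\Mod{\operatorname{Mod}}
\def\cb{\partial^*}
\def\eps{\varepsilon}
\def\a{\alpha}
\def\b{\beta}

\title{The Asymptotic Dimension of Artin Groups of Spherical Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An Artin group of simply laced spherical type acts on a module, with basis
indexed by the positive roots, that deforms a module for the Brauer algebra of
the same type. The extreme powers of the loop parameter in this module measure
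word length, and so the group has finite asymptotic dimension with linear
control. We show that, for a group with a geodesic combing and a finite
classifying space, any such bound can be lowered to the cohomological
dimension. Hence the asymptotic dimension of an Artin group of spherical type
is its rank. We also determine the asymptotic dimension of Artin groups of FC
type, of Coxeter groups, and of mapping class groups. In each case it is the
virtual cohomological dimension.

\bigskip\noindent
{\sc keywords:} Artin group, asymptotic dimension, Brauer algebra, Coxeter
group, mapping class group, root system
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $M$ be a Coxeter graph with $n$ nodes and let $A(M)$ be its Artin group.
The graph is \emph{spherical} if its Coxeter group is finite. We are concerned
with the dimension of $A(M)$ at large scale, which is defined as follows.

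A \emph{labelling} of a metric space $Z$ is a map $s$ from $Z$ to a set of
labels. It is \emph{$D$-bounded} if its fibres have diameter at most $D$. It has
\emph{order at most $m$ at scale $r$} if every subset of diameter at most $r$
carries at most $m+1$ labels. Gromov's \emph{asymptotic dimension} $\asdim Z$ is
the least $m$ such that, for each $r\ge1$, there is a $D(r)$-bounded labelling of
order at most $m$ at scale $r$. Requiring $D(r)$ to be linear in $r$ gives the
\emph{asymptotic Assouad--Nagata dimension} $\AN Z$. Neither number increases on
passing to a quasi-isometrically embedded subspace. In particular, both are
invariants of finitely generated groups.

\begin{Thm}\label{th:main}
If $M$ is spherical with $n$ nodes, then $\asdim A(M)=n$ and
$\AN A(M)\le n+1$.
\end{Thm}

Bell \& Fujiwara \cite{BF} found the asymptotic dimension for the types
${\rm A}_n$ and ${\rm B}_n$. Type ${\rm D}_n$ follows, as that group is an
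extension of a braid group by a free group. For ${\rm E}_6$, ${\rm E}_7$,
${\rm E}_8$, ${\rm F}_4$ and ${\rm H}_4$ we know of no earlier proof even of
finiteness. Linearity gives only the weaker property of finite decomposition
complexity \cite{GTY}.

Our first step resembles the method by which Cohen, Frenk \& Wales \cite{CFW}
bound the dimension of a Brauer algebra from below. They use modules with bases
indexed by orbits of sets of mutually orthogonal roots. In these modules the
extreme power of the loop parameter $\delta$ can be located, and it does not
cancel. We take the module for the orbit of single roots, in its deformed
version \cite{CW,Digne,CGW}, and use the extreme power to bound distances from
below. This places $A(M)$ in a Euclidean building and gives a bound for
$\AN A(M)$ of the order of the number of roots. The non-cancellation needed
here goes back to Krammer \cite{Kra}, see also \cite{CW,Digne}, and the short
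argument we give for it is that of H\'ee \cite{Hee}.

The remaining task is to bring this bound down to $n$, and it can be carried
out in general. Call a metric space $Y$ \emph{combed} if there are a constant
$L\ge1$ and, for all $x,y\in Y$, a unit speed geodesic $\gamma_{xy}$ from $x$ to
$y$, constant after arrival, such that
\[
d(\gamma_{xy}(t),\gamma_{xy'}(t))\le L\,d(y,y')+L
\qquad(x,y,y'\in Y,\ t\ge0).
\]

\begin{Thm}\label{th:general}
Let $G$ be a group with a finite $K(G,1)$ that is quasi-isometric to a combed
space. If $\AN G$ is finite, then
\[
\asdim G=\cd G\qquad\mbox{and}\qquad\AN G\le\cd G+1.
\]
\end{Thm}

Both the hypotheses on $G$ and the finiteness of $\AN G$ are already known, up
to finite index, for Coxeter groups and mapping class groups. The resulting
values are listed in Table \ref{table:dims}; see Corollaries \ref{cor:FC} and
\ref{cor:mcg}.

\begin{table}[ht]
\begin{center}
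\begin{tabular}{|l|l|}
\hline
$G$ & $\asdim G$\\
\hline
$A(M)$, $M$ spherical & number of nodes of $M$\\
$A(M)$, $M$ of FC type & largest size of a spherical subgraph\\
Coxeter group $W$ of finite rank & $\vcd W$\\
$\Mod(S_g)$, $g\ge2$ & $4g-5$\\
$\Mod(S_{g,p})$, $g,p\ge1$ & $4g-4+p$\\
\hline
\end{tabular}
\end{center}
\caption{\label{table:dims}Asymptotic dimensions}
\end{table}

For mapping class groups, these values were obtained in genus at most two in
\cite{BF}. In higher genus, finiteness is due to Bestvina, Bromberg \& Fujiwara
\cite{BBF}, and the best upper bound known to us is quadratic in the complexity
of the surface \cite{BHS}. For Coxeter groups, finiteness is due to
Dranishnikov \& Januszkiewicz \cite{DJ}. Earlier sharp results include those of
Buyalo \& Lebedeva \cite{BL} on hyperbolic groups, and Wright's bound
\cite{Wright} for CAT(0) cube complexes.

The work closest to the proof of Theorem \ref{th:general} is that of
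Dranishnikov \cite{DraCoh}. He describes finite asymptotic dimension by means of
bounded integral cochains, and constructs a space whose asymptotic dimension
does not grow on multiplication by a line. Lemma \ref{lm:drop} is a quantitative
form of his obstruction argument, and Lemma \ref{lm:annulus} exploits the
phenomenon in his example, with the radial direction in the role of the line.
The averaging in Lemma \ref{lm:real} is in the spirit of the Federer--Fleming
deformation theorem.

The module is treated in Section \ref{sec:rep}. After preparing chain
contractions in Section \ref{sec:contr} and a procedure for relabelling in
Section \ref{sec:relab}, we bound the dimension by $\cd G+1$ in Section
\ref{sec:upb} and remove the extra unit in Section \ref{sec:sharp}. The proofs
of both theorems are completed there.

\section{Representations of the Artin monoid}\label{sec:rep}

Throughout this section, $M$ is connected and spherical. Write $\sigma_k$ for
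the generators of $A=A(M)$, $A^+$ for the monoid they generate, and $\Delta$ for
the Garside element. We use the following standard facts \cite{BS,Del}.
Conjugation by $\Delta$ permutes the generators. The length of $\Delta$ is the
number of positive roots. An element of $A^+$ is divisible by $\Delta$ if and
only if it is right divisible by every generator. Each $g\in A$ can be written
uniquely as $\Delta^{\inf g}b$ with $b\in A^+$ not divisible by $\Delta$. Put
\[
\|g\|=\max(-\inf g,\,-\inf g^{-1}).
\]
The word length of $g$ with respect to the divisors of $\Delta$ lies between
$\|g\|$ and $3\|g\|$.

Suppose first that $M$ is simply laced. Let $\Phi^+$ be the set of positive
roots, with simple roots $\a_k$ and normalized by $(\b,\b)=2$. Let $\Lambda$ be
the free $\Q[[\eps]]$-module with basis $x_\b$ $(\b\in\Phi^+)$. Put $q=1/2$ and
\begin{equation}\label{eq:tau}
\tau_kx_\b=\begin{cases}
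0&\mbox{if }\b=\a_k,\\
q\,x_{\b-\a_k}&\mbox{if }(\a_k,\b)=1,\\
x_\b&\mbox{if }(\a_k,\b)=0,\\
(1-q^2)x_\b+q\,x_{\b+\a_k}&\mbox{if }(\a_k,\b)=-1.
\end{cases}
\end{equation}
By \cite{CW}, there are $T_{k,\b}\in\Q$, with $T_{k,\a_k}\ne0$, such that
\[
\rho(\sigma_k)x_\b=\tau_kx_\b+\eps\,T_{k,\b}\,x_{\a_k}
\]
defines a representation $\rho$ of $A$ on $\Lambda[\eps^{-1}]$. Up to a scalar it
factors through the Birman--Murakami--Wenzl algebra of type $M$ \cite{CGW},
whose loop parameter $\delta$ has a simple pole at $\eps=0$. So the lowest power
of $\eps$ corresponds to the highest power of $\delta$. For $b\in A^+$, let
$\tau(b)$ be the reduction of $\rho(b)$ modulo $\eps$. Its entries are
nonnegative.

\begin{Lm}\label{lm:leading}
For $g\in A$, the least exponent of $\eps$ in an entry of $\rho(g)$ is $\inf g$.
\end{Lm}

\begin{proof}
We first show, by induction on the length of $b\in A^+$, that
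$\tau(b)x_{\a_k}=0$ forces $b$ to be right divisible by $\sigma_k$. Clearly
$b\ne1$. Write $b=b'\sigma_j$, where we may assume $j\ne k$. If $j$ and $k$ are
not adjacent, then $\tau(b')x_{\a_k}=0$, and induction applies. If they are
adjacent, then by (\ref{eq:tau}) and nonnegativity $\tau(b')$ kills both
$x_{\a_k}$ and $x_{\a_k+\a_j}$. The former gives $b'=b''\sigma_k$. The latter now
gives $\tau(b'')x_{\a_j}=0$, so $b''$ is right divisible by $\sigma_j$. Thus $b$
ends in $\sigma_j\sigma_k\sigma_j=\sigma_k\sigma_j\sigma_k$, as required. In
particular, $\tau(b)\ne0$ if $\Delta$ does not divide $b$.

Next, $\tau(\Delta)$ kills every $x_{\a_k}$. Suppose that it kills $x_\b$ and
that $(\a_k,\b)=-1$. As $\Delta\sigma_k=\sigma_{k'}\Delta$ for some $k'$, it kills
$\tau_kx_\b$, and hence $x_{\b+\a_k}$. By induction on height, $\tau(\Delta)=0$.
The determinant of $\rho(\sigma_k)$ is a nonzero rational multiple of $\eps$, and
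the length of $\Delta$ is the rank of $\Lambda$. Therefore
$\eps^{-1}\rho(\Delta)$ is an automorphism of $\Lambda$. The lemma follows on
writing $g=\Delta^{\inf g}b$.
\end{proof}

\begin{Prop}\label{prop:finite}
For every spherical graph $M$, the number $\AN A(M)$ is finite.
\end{Prop}

\begin{proof}
Finiteness of $\AN$ is preserved by finite products \cite{LS}, so we may take
$M$ connected. Let $M$ be simply laced. The lattices in $\Lambda[\eps^{-1}]$ are
the vertices of the product of a Euclidean building and a line. The metric of
this product is bi-Lipschitz equivalent on vertices to
\[
d(\Lambda_1,\Lambda_2)=\min\{k\mid
\eps^k\Lambda_1\subseteq\Lambda_2\subseteq\eps^{-k}\Lambda_1\}.
\]
By Lemma \ref{lm:leading}, $d(\Lambda,\rho(g)\Lambda)=\|g\|$, so the orbit map is a
quasi-isometric embedding. Every Euclidean building, locally finite or not, has
finite Assouad--Nagata dimension \cite{LS}. This settles the simply laced case.

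For any other $M$ there is, by \cite{Crisp}, an injective homomorphism $\iota$ from
$A$ to an Artin group $A'$ of simply laced spherical type with
$\iota(\Delta)=\Delta'$ and $\iota(A^+)=\iota(A)\cap A'^+$. It preserves $\inf$,
and so is a quasi-isometric embedding.
\end{proof}

\section{Contractions}\label{sec:contr}

From here until the proof of Theorem \ref{th:general}, the group $G$ is as in
that theorem, $n=\cd G\ge1$, and $Y$ is a combed space quasi-isometric to $G$. The
letter $C$ denotes a constant that may change from one occurrence to the next.
It depends on $G$ and $Y$, but never on a scale or a radius. All dimensions that
occur are bounded in terms of $n$ and $\AN Y$.

A \emph{$k$-simplex} of $Z\subseteq Y$ is a tuple $\tau=(x_0,\ldots,x_k)$ of points
of $Z$. A simplex or a set is \emph{$r$-small} if its diameter is at most $r$.
Chains are finite integral combinations of simplices, with the usual boundary
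$\partial$. Cochains are functions on simplices, not necessarily alternating,
and $\cb u=u\circ\partial$. The \emph{norm} of a chain is the sum of the absolute
values of its coefficients. Its \emph{mass} is the same sum with each simplex
weighted by $\prod_{i=1}^k(1+d(x_{i-1},x_i))$. For two maps $f$ and $f'$, the prism
operator
\[
Q(x_0,\ldots,x_k)=\sum_i(-1)^i(fx_0,\ldots,fx_i,f'x_i,\ldots,f'x_k)
\]
satisfies $\partial Q+Q\partial=f'-f$.

\begin{Lm}\label{lm:h}
There is a linear map $h$ of degree one on the chains of $Y$ with the following
properties, for $r\ge1$ and $\tau$ an $r$-small $k$-simplex.
\begin{itemize}
\item[(i)] The chain $h\tau$ lies within distance $Cr$ of $\tau$ and has mass at
most $Cr^{k+1}$.
\item[(ii)] If $k>n$, then $\tau=\partial h\tau+h\partial\tau$.
\end{itemize}
\end{Lm}

\begin{proof}
Let $X$ be the universal cover of a finite simplicial $K(G,1)$. Let $f$ be a
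quasi-isometry from $Y$ to the vertex set of $X$, with coarse inverse $f'$.

We recall the cone inequality, cf.\ \cite[Chapter 10]{ECHLPT}: a reduced
simplicial cycle $z$ of $X$ lying within distance $D\ge1$ of a vertex $v$ bounds
a chain that lies within $CD$ of $v$ and whose norm is at most $CD$ times that
of $z$. To see this, consider the maps $u\mapsto f(\gamma_{f'v,f'u}(i))$ on
vertices, for integers $0\le i\le CD$. They are uniformly coarsely Lipschitz,
and consecutive ones are uniformly close. The first is constant, and the last
is uniformly close to the identity on the support of $z$. As $X$ is contractible
and cocompact, cycles of bounded norm and diameter have fillings of bounded norm
and diameter. By induction on dimension, the maps extend to chain maps joined by
chain homotopies, all with uniform bounds on norm and support. The sum of the
homotopies fills $z$.

Define a chain map $\psi$ from the chains of $Y$ to the simplicial chains of $X$
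by taking $\psi=f$ on points and letting $\psi\tau$ be such a filling of
$\psi\partial\tau$. For an $r$-small $k$-simplex $\tau$, the chain $\psi\tau$ has norm
at most $Cr^k$ and lies within $Cr$ of $f(x_0)$.

Comparison with a projective resolution of $\Z$ of length $n$ gives a
$G$-equivariant, augmentation preserving chain map $e$ of the simplicial chains
of $X$ that vanishes above degree $n$. By cocompactness it is bounded in norm
and in displacement. Order the vertices of $X$ and let $\Psi$ be $e\psi$ followed
by $f'$. Then $\Psi\tau$ has mass at most $Cr^k$, lies within $Cr$ of $\tau$, and
is zero if $k>n$.

Finally, let $x*c$ be the chain obtained by prefixing $x$ to each simplex of $c$,
and define recursively
\[
h\tau=x_0*(\tau-\Psi\tau-h\partial\tau).
\]
The chain in parentheses is a reduced cycle, so
$\partial h+h\partial=1-\Psi$, whence (ii). Prefixing $x_0$ multiplies its mass by at
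most $Cr$, so (i) follows by induction on $k$.
\end{proof}

Fix a point $o\in Y$. Write $|x|=d(o,x)$, $S_t=\{x\mid |x|=t\}$ and
$\pi_tx=\gamma_{ox}(t)$. Then $\pi_t$ sends a point $x$ with $|x|\ge t$ to a point of
$S_t$ at distance $|x|-t$. For $r\ge1$ it sends $r$-small sets to $2Lr$-small sets.
On spheres, the contraction can be extended by one degree.

\begin{Lm}\label{lm:H}
For $r\ge1$ and $t\ge Cr$, there is a linear map $H$ of degree one, defined on the
$r$-small simplices of $S_t$ of dimensions $n-1$ and $n$ and with values in the
chains of $Y$, such that
\[
\tau=\partial H\tau+H\partial\tau
\]
for each such $n$-simplex. Moreover, $H\tau$ lies within $Cr$ of $\tau$ and has norm
at most $Cr^{n+2}$.
\end{Lm}

\begin{proof}
Let $j$ be an integer constant, to be chosen shortly, and assume $t\ge2jr$. Put
$\pi'=\pi_{t-2jr}$. Adding the prism operators between consecutive members of
$\pi',\pi_{t-(2j-1)r},\ldots,\pi_t$, we get a map $P$ with
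$\partial P+P\partial=1-\pi'$ on chains of $S_t$.

Let $\chi$ be the linear map that keeps a simplex if $|x_0|\ge t-jr$ and kills it
otherwise. Put $\theta=\partial\chi-\chi\partial$. Then
$\theta\partial=-\partial\theta$, and $\theta$ kills each simplex whose vertices are
all on the same side of the radius $t-jr$. By Lemma \ref{lm:h}(i), we can choose
$j$, independently of $r$ and $t$, so that $\theta h\tau=\theta h\pi'\tau=0$ for every
$r$-small $n$-simplex $\tau$ of $S_t$.

We compute $\theta P\tau$ in two ways. As $\chi\tau=\tau$ and $\chi\pi'\tau=0$,
\[
\theta P\tau=\partial\chi P\tau-\chi(\tau-\pi'\tau-P\partial\tau)
=\partial\chi P\tau+\chi P\partial\tau-\tau .
\]
As $P\tau$ has degree $n+1$, Lemma \ref{lm:h}(ii) gives
\[
\theta P\tau=\theta\partial hP\tau+\theta h(\tau-\pi'\tau-P\partial\tau)
=-\partial\theta hP\tau-\theta hP\partial\tau .
\]
Therefore $H=\chi P+\theta hP$ satisfies the identity. The bounds follow from
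Lemma \ref{lm:h}(i), since $P\tau$ consists of at most $C$ simplices, all within
$Cr$ of $\tau$.
\end{proof}

\section{Relabelling}\label{sec:relab}

Let $s$ be a labelling of $Z\subseteq Y$ of order at most $m$ at scale $R$. Its
\emph{nerve} is the simplicial complex, of dimension at most $m$, whose simplices
are the label sets of $R$-small subsets. We map $Z$ to the nerve by $\lambda$,
where the barycentric coordinates of $\lambda(x)$ are proportional to the numbers
$\max\{0,R/4-d(x,s^{-1}a)\}$. The following properties are immediate.
\begin{itemize}
\item The coordinate of $\lambda(x)$ at $s(x)$ is positive, and each label with a
positive coordinate occurs within $R/4$ of $x$.
\item Each $(R/2)$-small set is mapped into a single simplex.
\item The map $\lambda$ is $(C/R)$-Lipschitz.
\end{itemize}

For each set $\sigma$ of $m+1$ labels, fix an ordering. Let
$o_\sigma(x_0,\ldots,x_m)$ be the sign of the permutation if
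$(sx_0,\ldots,sx_m)$ is a permutation of $\sigma$, and zero otherwise. This cochain is
pulled back from a top-dimensional cochain of the nerve, so $\cb o_\sigma$ vanishes
on $R$-small simplices.

\begin{Def}\label{def:res}
Let $s$ have order at most $m$ at scale $r$. An \emph{$(r,B)$-resolution} of $s$ in
degree $m$ assigns to each set $\sigma$ of $m+1$ labels a subset $Z_\sigma$ of $Z$
and an integer valued function $u_\sigma$ on the $r$-small $(m-1)$-simplices of $Z$,
subject to the following conditions.
\begin{itemize}
\item[(R1)] $|u_\sigma|\le B$, and $\cb u_\sigma=o_\sigma$ on $r$-small simplices.
\item[(R2)] $u_\sigma$ vanishes on simplices having no vertex in $Z_\sigma$.
\item[(R3)] A point of $Z$ within $r$ of a point of $Z_\sigma$ has its label in
$\sigma$, and it lies in no $Z_{\sigma'}$ with $\sigma'\ne\sigma$.
\end{itemize}
If $\sigma$ is not the label set of an $r$-small subset, we always take
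$Z_\sigma=\emptyset$ and $u_\sigma=0$.
\end{Def}

\begin{Lm}\label{lm:drop}
Suppose $\AN Y\le m$, where $m\ge2$. For each $B$ there is a constant $K$ with the
following property. If $r\ge K$ and a labelling $s$ of $Z\subseteq Y$ has an
$(r,B)$-resolution in degree $m$, then $Z$ has a labelling $s'$ of order at most
$m-1$ at scale $r/K$ such that, for each $x\in Z$, either
\begin{itemize}
\item[(a)] $s'(x)$ is the $s$-label of a point within $r$ of $x$, or
\item[(b)] $s'(x)\in\sigma$ for some $\sigma$ such that $x$ is within $r$ of a point
of $Z_\sigma$.
\end{itemize}
In particular, if $s$ is $D$-bounded, then $s'$ is $(3D+2r)$-bounded.
\end{Lm}

\begin{proof}
Let $C_0$ be a constant for the inequality $\AN Y\le m$, and put
$r_0=r/(2C_0+2)$. Choose a $C_0r_0$-bounded labelling of $Z$ of order at most $m$ at
scale $r_0$, with nerve $\mathcal N$ and associated map $\lambda:Z\to\mathcal N$.
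Order the vertices of $\mathcal N$ and choose a point in each fibre. In this way
each simplex of $\mathcal N$ becomes an $r$-small simplex of $Z$. So $s$ induces a
simplicial map from $\mathcal N$ to the full simplex on the labels of $s$. We alter
it to a map $g$ into the $(m-1)$-skeleton.

Nothing is changed on the $(m-2)$-skeleton of $\mathcal N$. If $\tau$ is an
$(m-1)$-simplex with $u_\sigma(\tau)\ne0$, then by (R2) and (R3) the set $\sigma$ is
unique and $s$ maps $\tau$ into the $(m-1)$-sphere $\partial\sigma$. Replace $s|_\tau$ by
a piecewise linear map into $\partial\sigma$ that agrees with it on $\partial\tau$ and
differs from it by degree $-u_\sigma(\tau)$. The other $(m-1)$-simplices are left
alone.

Let $\kappa$ be an $m$-simplex of $\mathcal N$. If none of its faces was altered,
then $o_\sigma(\kappa)=0$ for all $\sigma$ by (R1). Thus $\kappa$ has at most $m$ labels,
and we put $g=s$ on $\kappa$. Otherwise, by (R3), all altered faces belong to the
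same $\sigma$, and the labels of $\kappa$ lie in $\sigma$. The map
$g:\partial\kappa\to\partial\sigma$ has degree
$o_\sigma(\kappa)-\cb u_\sigma(\kappa)=0$, so it extends to a piecewise linear map
$\kappa\to\partial\sigma$.

On each simplex, the data for these choices consist of a map between ordered
sets of at most $m+1$ elements and at most $m+1$ integers bounded by $B$. Making
the same choice for the same data, we get a Lipschitz constant for $g$ on
simplices that depends only on $m$ and $B$. Hence there is a constant $K_1$ such
that the coordinates of $F=g\lambda$ are $(K_1/r)$-Lipschitz on $(r_0/2)$-small sets.

Each $F(x)$ has at most $m$ nonzero coordinates. Let $s'(x)$ be a label whose
coordinate is at least $1/m$. For $K$ large enough, all $s'$-labels of an
$(r/K)$-small set have a nonzero coordinate at any one of its points. So there
are at most $m$ of them.

The vertices of the carrier of $\lambda(x)$ correspond to points within $r$ of $x$,
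which gives (a) or (b). In case (b), both $s(x)$ and $s'(x)$ lie in $\sigma$, whose
labels occur on an $r$-small set. So in either case $x$ is within $D+r$ of the
$s$-fibre of $s'(x)$.
\end{proof}

To apply the lemma we need bounded primitives. Over the reals, they can be
found by averaging.

\begin{Lm}\label{lm:real}
Let $m>n$, $r\ge1$ and $R\ge Cr$. Let $s$ be a labelling of $Y$ of order at most $m$
at scale $R$. For each set $\sigma$ of $m+1$ labels, there is a real valued function
$v_\sigma$ on the $r$-small $(m-1)$-simplices with the following properties.
\begin{itemize}
\item[(i)] $|v_\sigma|\le m+1$, and $\cb v_\sigma=o_\sigma$ on $r$-small simplices.
\item[(ii)] If $v_\sigma(\tau)\ne0$, then each label in $\sigma$ occurs within
$R/4+Cr$ of $\tau$.
\end{itemize}
\end{Lm}

\begin{proof}
Fix a smooth nonnegative $m$-form of integral one, compactly supported in the
interior of the standard $m$-simplex, and transport it to $\sigma$. For $m+1$ points
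in a common simplex of the nerve, let $\omega$ be the integral of this form over the
affine simplex that they span; it is zero unless the points lie in $\sigma$. Then
$|\omega|\le1$. By Stokes' theorem, $\cb\omega$ vanishes on any $m+2$ points in a common
simplex. Viewing labels as vertices of the nerve, we have $\omega\circ s=o_\sigma$.

Put $z=\omega\circ\lambda$, a cocycle on $(R/2)$-small simplices. The volume of an affine
simplex is at most the product of the lengths of its consecutive edges. As
$\lambda$ is $(C/R)$-Lipschitz, it follows that
\begin{equation}\label{eq:mass}
|z(c)|\le CR^{-m}\,\mathrm{mass}(c)
\end{equation}
for each $m$-chain $c$ of $(R/2)$-small simplices.

Let $Q$ be the prism operator from $\lambda$ to $s$, and put
$v_\sigma=\omega\circ Q+z\circ h$. The first term is bounded by $m$ and has coboundary
$o_\sigma-z$. Since $m>n$, the second has coboundary $z$ by Lemma \ref{lm:h}(ii). By
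(\ref{eq:mass}) and Lemma \ref{lm:h}(i), it is bounded by $C(r/R)^m$, which is at most
one when $R/r$ is large enough. This proves (i).

If $v_\sigma(\tau)\ne0$, then one of the affine simplices involved meets the interior of
$\sigma$. So each label in $\sigma$ has a positive coordinate in $\lambda(x)$ for some $x$
within $Cr$ of $\tau$. This proves (ii).
\end{proof}

\section{Rounding and upper bounding the dimension}\label{sec:upb}

We now turn the real primitives into integral ones. For a real number $y$, write
$\{y\}=y-\lfloor y\rfloor$; we apply this notation to cochains value by value.

\begin{Prop}\label{prop:upb}
\begin{itemize}
\item[(i)] $\AN Y\le n+1$.
\item[(ii)] For all $t\ge0$ and $r\ge1$, the sphere $S_t$ has a $Cr$-bounded labelling
of order at most $n$ at scale $r$.
\end{itemize}
\end{Prop}

\begin{proof}
Assume $\AN Y\le m$. We treat two cases at the same time.
\begin{itemize}
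\item[(I)] $m\ge n+2$, $Z=Y$, and $H=h$.
\item[(II)] $m=n+1$, $Z=S_t$ with $t\ge Cr$, and $H$ as in Lemma \ref{lm:H}.
\end{itemize}
In both cases, $\tau=\partial H\tau+H\partial\tau$ for every $r$-small $(m-1)$-simplex
$\tau$ of $Z$. Also, $H$ sends an $r$-small simplex to a chain within $Cr$ of it. Choose a
constant $C_1$ such that these chains consist of $C_1r$-small simplices.

Let $R=C_2r$, where $C_2$ is a sufficiently large constant, and take a $CR$-bounded
labelling $s$ of $Y$ of order at most $m$ at scale $R$. Let $v_\sigma$ be given by Lemma
\ref{lm:real} at scale $C_1r$. On the $r$-small $(m-1)$-simplices of $Z$, put
\[
u_\sigma=v_\sigma-\cb\{v_\sigma\circ H\}.
\]
Then $|u_\sigma|\le2m+1$ and $\cb u_\sigma=o_\sigma$. The identity for $H$ gives
$v_\sigma=o_\sigma\circ H+\cb(v_\sigma\circ H)$, so
\[
u_\sigma=o_\sigma\circ H+\cb\lfloor v_\sigma\circ H\rfloor
\]
is integer valued. This is (R1).

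Let $Z_\sigma$ be the set of points of $Z$ within $R/3$ of which each label in $\sigma$
occurs. For $C_2$ large, (R2) follows from Lemma \ref{lm:real}(ii). A ball of radius
$R/2$ carries at most $m+1$ labels, which gives (R3). So $s|_Z$ has an
$(r,2m+1)$-resolution. By Lemma \ref{lm:drop}, for $r\ge C$ the space $Z$ has a
$Cr$-bounded labelling of order at most $m-1$ at scale $r/C$.

In case (I), this says $\AN Y\le m-1$. Since $\AN Y$ is finite, (i) follows by
descending induction on $m$. Case (II) then applies and yields (ii) for $t\ge Cr$. For
smaller $t$, a single label will do.
\end{proof}

\section{Changing labels along rays and the sharp bound}\label{sec:sharp}

Pulling back a labelling of $S_t$ by $\pi_t$ gives a labelling of order $n$ of everything
outside that sphere, but its fibres are unbounded. We need to replace all labels by new
ones, somewhere further out, without raising the order. The next lemma does this. Its
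point is that the thickness $T$ is allowed to be an arbitrary function of the scale.

\begin{Lm}\label{lm:annulus}
For each $p\ge C$ there is $T\ge4p$ with the following property. For every $t\ge Cp$, the
annulus $Z=\{x\mid t\le|x|<t+T\}$ has a labelling by elements of $S_t\times\{0,1\}$, of
order at most $n$ at scale $p/C$, such that the label $(y,j)$ of a point $x$ satisfies
\begin{itemize}
\item[(i)] $d(y,\pi_tx)\le Cp$;
\item[(ii)] $j=0$ if $|x|\le t+p$, and $j=1$ if $|x|\ge t+T-p$.
\end{itemize}
\end{Lm}

\begin{proof}
Put $r=2Lp$, so that $\pi_t$ sends $p$-small sets to $r$-small sets.

\smallskip\noindent\emph{A labelling of the sphere.}
Let $C_1$ be a constant such that the chains $H\tau$ of Lemma \ref{lm:H} lie within $C_1r$
of every vertex of $\tau$, and put $t_0=t-C_1r$. Use Proposition \ref{prop:upb}(ii) to label
$S_{t_0}$ at a scale that is a large constant multiple of $r$, and compose with
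$\pi_{t_0}$. This gives a labelling $s$ of $\{x\mid|x|\ge t_0\}$, of order at most $n$ at
scale $(2C_1+2)r$, whose restriction to $S_t$ is $Cr$-bounded.

For a set $\sigma$ of $n+1$ labels, put $w_\sigma=o_\sigma\circ H$. Let $Z_\sigma$ be the set of
points of $S_t$ within $C_1r$ of which each label in $\sigma$ occurs. By Lemma \ref{lm:H},
these data form an $(r,B)$-resolution of $s|_{S_t}$ in degree $n$. Here $B=Cr^{n+2}\ge1$
depends on $r$, but not on $t$.

Since $Y$ is quasi-isometric to $G$, there is a constant $c$ such that a $c$-separated set
meets each ball in a number of points that is bounded in terms of the radius of the ball.
We may assume that the labelling of $S_{t_0}$ factors through a nearest point map to a
maximal $c$-separated subset. Then each label occurs on an $r$-small subset of $S_t$ together
with only boundedly many others. So the labels $b$ can be given colours
$\mathrm{col}(b)\in\{1,\ldots,k\}$, with $k$ depending only on $r$, in such a way that distinct
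labels on an $r$-small subset of $S_t$ have distinct colours.

\smallskip\noindent\emph{A labelling of the annulus.}
Put
\[
J=4(B+2)p,\qquad T=(k+1)J,\qquad t_b=t+J\,\mathrm{col}(b).
\]
For $x\in Z$ with $s(\pi_tx)=b$, let $\tilde s(x)$ be $(b,0)$ if $|x|<t_b$, and $(b,1)$
otherwise. On a $p$-small set at most one $b$ occurs in both versions. So $\tilde s$ has
order at most $n+1$ at scale $p$. We will show that it has a $(p,n+4)$-resolution in
degree $n+1$.

Let $\tilde\sigma$ be a set of $n+2$ labels occurring on a $p$-small set. It consists of both
versions of one label $b$ from a set $\sigma$ of $n+1$ labels, together with the versions of the
other labels in $\sigma$ that are in use at radius $t_b$. The latter are in use at all radii
strictly between $t_b-J$ and $t_b+J$. Put $\sigma^+=\tilde\sigma\setminus\{(b,0)\}$, ordered in the
same way as $\sigma$, and put
\[
Z_{\tilde\sigma}=\{x\in Z\mid\pi_tx\in Z_\sigma,\ t_b-p\le|x|\le t_b+J/2\}.
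\]
These sets satisfy (R3), by (R3) for $s|_{S_t}$ and the choice of colours.

Let $\eta(x)$ be $0$ for $|x|\le t_b$, be $1$ for $|x|\ge t_b+Bp$, and be linear in $|x|$ in
between. Write $w=w_\sigma\circ\pi_t$ and
$(\eta w)(x_0,\ldots,x_{n-1})=\eta(x_0)\,w(x_0,\ldots,x_{n-1})$. On $p$-small $n$-simplices, consider
\begin{equation}\label{eq:cutoff}
o_{\sigma^+}-\cb\lfloor\eta w\rfloor .
\end{equation}
This is zero if all vertices have radius less than $t_b$. It is also zero if all vertices have
radius in $[t_b+Bp,\,t_b+J)$, because there $\eta=1$ and
$o_{\sigma^+}=o_\sigma\circ\pi_t=\cb w$. Define $u$ to be (\ref{eq:cutoff}) on simplices with a vertex
of radius less than $t_b+Bp$, and zero on the others. Then (R2) holds for $u$ and
$Z_{\tilde\sigma}$, by (R2) for $w_\sigma$.

To bound $u$, observe that
\[
\cb(\eta w)(x_0,\ldots,x_n)=\eta(x_0)\,\cb w(x_0,\ldots,x_n)
+(\eta(x_1)-\eta(x_0))\,w(x_1,\ldots,x_n).
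\]
Both terms have absolute value at most one, since $|\cb w|\le1$, $|w|\le B$ and
$|\eta(x_1)-\eta(x_0)|\le1/B$. Rounding changes the coboundary by at most $n+1$. Hence
$|u|\le n+4$.

Now let $\kappa$ be a $p$-small $(n+1)$-simplex. If all its vertices have radius at least
$t_b+Bp$, then $\cb u(\kappa)=0=o_{\tilde\sigma}(\kappa)$. Otherwise $u$ agrees with
(\ref{eq:cutoff}) on all its faces, so $\cb u(\kappa)=\cb o_{\sigma^+}(\kappa)$. If no face has label
set $\sigma^+$, then both this number and $o_{\tilde\sigma}(\kappa)$ vanish. If some face does, then all
labels of $\kappa$ lie in $\tilde\sigma$. As $\sigma^+$ is a facet of $\tilde\sigma$, we then have
$\cb o_{\sigma^+}(\kappa)=\pm o_{\tilde\sigma}(\kappa)$, with a sign depending only on the orderings.
Thus $u_{\tilde\sigma}=\pm u$ satisfies (R1).

\smallskip\noindent\emph{Conclusion.}
By Proposition \ref{prop:upb}(i), Lemma \ref{lm:drop} applies to $\tilde s$ with $m=n+1$. The bound
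$n+4$ does not depend on $p$, so we obtain a labelling of $Z$ of order at most $n$ at scale $p/C$.
Replace each of its labels $(b,j)$ by $(y,j)$, where $y\in S_t$ is a chosen point with $s(y)=b$.

If $x$ receives the label $(b,j)$, then by (a) and (b) of Lemma \ref{lm:drop} the labels $b$ and
$s(\pi_tx)$ occur on a common $r$-small subset of $S_t$. As $s|_{S_t}$ is $Cr$-bounded, (i) follows.
The radii $t_b$ and the sets $Z_{\tilde\sigma}$ are more than $2p$ away from both ends of the annulus,
so (a) and (b) also give (ii).
\end{proof}

\noindent{\bf Proof of Theorem \ref{th:general}.}
If $\cd G=0$, then $G$ is trivial, so assume $n=\cd G\ge1$. The bound on $\AN G$ is Proposition
\ref{prop:upb}(i). The inequality $\cd G\le\asdim G$ holds for every group with a finite $K(G,1)$;
see \cite{DraCoh}. It remains to prove $\asdim Y\le n$.

Fix a large $p$ and take $T$ from Lemma \ref{lm:annulus}. Choose $t_0$ large enough for that lemma,
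and put $t_i=t_0+iT$ for $i\ge0$. Let $R=C_1p$, where $C_1$ is a sufficiently large constant. By
Proposition \ref{prop:upb}(ii), each $S_{t_i}$ has a $CR$-bounded labelling $a_i$ of order at most
$n$ at scale $R$. We take their label sets to be disjoint, and we add one further label $*$.

Give the label $*$ to all points with $|x|<t_0$. On the annulus $t_i\le|x|<t_{i+1}$, use the
labelling of Lemma \ref{lm:annulus}, and substitute
\[
(y,1)\mapsto a_i(y),\qquad (y,0)\mapsto a_{i-1}(\pi_{t_{i-1}}y),
\]
where the second value is read as $*$ if $i=0$.

A point that receives a label of $a_i$ has radius in $[t_i,t_{i+2})$. By Lemma
\ref{lm:annulus}(i), it lies within $2T+Cp$ of the corresponding fibre of $a_i$. The points labelled
$*$ have radius less than $t_1$. So our labelling of $Y$ is bounded.

Consider a $(p/C)$-small set $U$. If it lies in a single annulus, it has at most $n+1$ labels,
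because substitution cannot increase their number. If it meets the ball $|x|<t_0$, its only label
is $*$. Otherwise it has points on both sides of $S_{t_i}$ for some $i\ge1$. We apply Lemma
\ref{lm:annulus} on each side.
\begin{itemize}
\item A point $x\in U$ on the inner side has label $a_{i-1}(y)$, with $y$ within $Cp$ of
$\pi_{t_{i-1}}x$.
\item A point $x\in U$ on the outer side has label $a_{i-1}(\pi_{t_{i-1}}y)$, with $y$ within $Cp$
of $x$.
\end{itemize}
So all labels of $U$ are values of $a_{i-1}$ on a $Cp$-small subset of $S_{t_{i-1}}$. For $C_1$ large
enough, there are at most $n+1$ of them. The labelling therefore has order at most $n$ at scale
$p/C$. As $p$ is arbitrarily large, $\asdim Y\le n$.\qed

\bigskip\noindent{\bf Proof of Theorem \ref{th:main}.}
The group $A(M)$ has a finite $K(A(M),1)$ and cohomological dimension $n$; see \cite{Del,Sal}. With
respect to the divisors of $\Delta$, it has an automatic structure consisting of geodesics
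\cite{Charney}. So the corresponding Cayley graph is combed. By Proposition \ref{prop:finite},
$\AN A(M)$ is finite. Now Theorem \ref{th:general} applies.\qed

\bigskip
A Coxeter graph is of \emph{FC type} if every set of nodes without an edge labelled $\infty$ is
spherical.

\begin{Cor}\label{cor:FC}
If $M$ is of FC type and its largest spherical set of nodes has size $d$, then $\asdim A(M)=d$.
\end{Cor}

\begin{proof}
The Artin group of an induced subgraph is a subgroup of $A(M)$ by \cite{Lek}. So Theorem
\ref{th:main} gives the lower bound, and it settles the case where $M$ is spherical.

Otherwise, choose a node $i$ on an edge labelled $\infty$. Let $N$ be the set of the other nodes whose
label with $i$ is finite. Then
\[
A(M)=A(M\setminus\{i\})*_{A(N)}A(N\cup\{i\}).
\]
A spherical subset of $N$ remains spherical when $i$ is added, so it has size at most $d-1$. The
upper bound follows by induction on the number of nodes from Dranishnikov's inequality
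\cite{DraAm}
\[
\asdim(G_1*_{G_0}G_2)\le\max\{\asdim G_1,\ \asdim G_2,\ \asdim G_0+1\}.\qedhere
\]
\end{proof}

\begin{Cor}\label{cor:mcg}
Let $G$ be a Coxeter group of finite rank, or the mapping class group of an orientable surface of
finite type. Then $\asdim G=\vcd G$ and $\AN G\le\vcd G+1$.
\end{Cor}

\begin{proof}
We apply Theorem \ref{th:general} to a torsion-free subgroup of finite index.

For a Coxeter group, such a subgroup acts freely and cocompactly on the Davis complex. This complex
is CAT(0) \cite{Davis}, and hence combed. The group embeds quasi-isometrically in a finite product
of trees \cite{DJ}, so $\AN G$ is finite.

For a mapping class group, such a subgroup has a finite classifying space, and its cohomological
dimension is as in Table \ref{table:dims}; see \cite{Harer}. Finiteness of $\AN G$ is proved in
\cite{Hume}. By \cite{HHP}, the group acts properly and coboundedly on an injective metric space. An
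injective space has a conical geodesic bicombing \cite{Lang}, and reparametrizing its geodesics by
arc length shows that the space is combed, with $L=2$.
\end{proof}

\begin{remark}
The thickness $T$ in Lemma \ref{lm:annulus} is not linear in the scale. For this reason our argument
does not decide whether $\AN G$ is $\cd G$ or $\cd G+1$. Nor does it produce a finite bound by
itself. That has to come from elsewhere, and for Artin groups of spherical type it comes from the
module on the positive roots.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BHS} J.~Behrstock, M.~F.~Hagen, A.~Sisto, {\it Asymptotic dimension and small-cancellation
for hierarchically hyperbolic spaces and groups}, Proc.\ London Math.\ Soc., {\bf 114} (2017)
890--926.

\bibitem{BF} G.~Bell, K.~Fujiwara, {\it The asymptotic dimension of a curve graph is finite},
J.~London Math.\ Soc., {\bf 77} (2008) 33--50.

\bibitem{BBF} M.~Bestvina, K.~Bromberg, K.~Fujiwara, {\it Constructing group actions on quasi-trees
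and applications to mapping class groups}, Publ.\ Math.\ IH\'ES, {\bf 122} (2015) 1--64.

\bibitem{BS} E.~Brieskorn, K.~Saito, {\it Artin-Gruppen und Coxeter-Gruppen}, Invent.\ Math.,
{\bf 17} (1972) 245--271.

\bibitem{BL} S.~Buyalo, N.~Lebedeva, {\it Dimensions of locally and asymptotically self-similar
spaces}, St.~Petersburg Math.~J., {\bf 19} (2008) 45--65.

\bibitem{Charney} R.~Charney, {\it Geodesic automation and growth functions for Artin groups of
finite type}, Math.\ Ann., {\bf 301} (1995) 307--324.

\bibitem{CFW} A.~M.~Cohen, B.~Frenk, D.~B.~Wales, {\it Brauer algebras of simply laced type},
Israel J.~Math., {\bf 173} (2009) 335--365.

\bibitem{CGW} A.~M.~Cohen, D.~A.~H.~Gijsbers, D.~B.~Wales, {\it BMW algebras of simply laced type},
J.~Algebra, {\bf 286} (2005) 107--153.

\bibitem{CW} A.~M.~Cohen, D.~B.~Wales, {\it Linearity of Artin groups of finite type}, Israel
J.~Math., {\bf 131} (2002) 101--123.

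\bibitem{Crisp} J.~Crisp, {\it Injective maps between Artin groups}, in: Geometric group theory
down under, de Gruyter, Berlin, 1999, 119--137.

\bibitem{Davis} M.~W.~Davis, {\it The geometry and topology of Coxeter groups}, Princeton
University Press, 2008.

\bibitem{Del} P.~Deligne, {\it Les immeubles des groupes de tresses g\'en\'eralis\'es}, Invent.\
Math., {\bf 17} (1972) 273--302.

\bibitem{Digne} F.~Digne, {\it On the linearity of Artin braid groups}, J.~Algebra, {\bf 268}
(2003) 39--57.

\bibitem{DraAm} A.~Dranishnikov, {\it On asymptotic dimension of amalgamated products and
right-angled Coxeter groups}, Algebr.\ Geom.\ Topol., {\bf 8} (2008) 1281--1293.

\bibitem{DraCoh} A.~Dranishnikov, {\it Cohomological approach to asymptotic dimension}, Geom.\
Dedicata, {\bf 141} (2009) 59--86.

\bibitem{DJ} A.~Dranishnikov, T.~Januszkiewicz, {\it Every Coxeter group acts amenably on a compact
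space}, Topology Proc., {\bf 24} (1999) 135--141.

\bibitem{ECHLPT} D.~B.~A.~Epstein, J.~W.~Cannon, D.~F.~Holt, S.~V.~F.~Levy, M.~S.~Paterson,
W.~P.~Thurston, {\it Word processing in groups}, Jones and Bartlett, Boston, 1992.

\bibitem{GTY} E.~Guentner, R.~Tessera, G.~Yu, {\it A notion of geometric complexity and its
application to topological rigidity}, Invent.\ Math., {\bf 189} (2012) 315--357.

\bibitem{HHP} T.~Haettel, N.~Hoda, H.~Petyt, {\it Coarse injectivity, hierarchical hyperbolicity and
semihyperbolicity}, Geom.\ Topol., {\bf 27} (2023) 1587--1633.

\bibitem{Harer} J.~L.~Harer, {\it The virtual cohomological dimension of the mapping class group of
an orientable surface}, Invent.\ Math., {\bf 84} (1986) 157--176.

\bibitem{Hee} J.-Y.~H\'ee, {\it Une d\'emonstration simple de la fid\'elit\'e de la repr\'esentation
de Lawrence--Krammer--Paris}, J.~Algebra, {\bf 321} (2009) 1039--1048.

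\bibitem{Hume} D.~Hume, {\it Embedding mapping class groups into a finite product of trees}, Groups
Geom.\ Dyn., {\bf 11} (2017) 613--647.

\bibitem{Kra} D.~Krammer, {\it Braid groups are linear}, Annals of Math., {\bf 155} (2002) 131--156.

\bibitem{Lang} U.~Lang, {\it Injective hulls of certain discrete metric spaces and groups},
J.~Topol.\ Anal., {\bf 5} (2013) 297--331.

\bibitem{LS} U.~Lang, T.~Schlichenmaier, {\it Nagata dimension, quasisymmetric embeddings, and
Lipschitz extensions}, Int.\ Math.\ Res.\ Not.\ (2005) 3625--3655.

\bibitem{Lek} H.~van der Lek, {\it The homotopy type of complex hyperplane complements}, Ph.D.\
thesis, Nijmegen, 1983.

\bibitem{Sal} M.~Salvetti, {\it The homotopy type of Artin groups}, Math.\ Res.\ Lett., {\bf 1}
(1994) 565--577.

\bibitem{Wright} N.~Wright, {\it Finite asymptotic dimension for ${\rm CAT}(0)$ cube complexes},
Geom.\ Topol., {\bf 16} (2012) 527--554.

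\end{thebibliography}
\end{document}
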